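\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{star}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}

\title[Groups quasi-isometric to arbitrary RAAGs]{Cubulating groups quasi-isometric to arbitrary right-angled Artin groups}
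\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated group quasi-isometric to a right-angled Artin group acts cocompactly on a CAT(0) cube complex with finitely generated, virtually abelian stabilizers. No assumption is made on the defining graph. The rank of the stabilizers is bounded by an invariant of this graph, and when the invariant vanishes the action is geometric. This extends the cubulation theorem of Huang and Kleiner, which treats right-angled Artin groups with finite outer automorphism group. We deduce that groups quasi-isometric to right-angled Artin groups satisfy a strong Tits alternative and have no infinite Kazhdan subgroups. We also show that infinite stabilizers cannot be avoided, even for right-angled Artin groups that admit no transvections.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
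The \emph{right-angled Artin group} (RAAG) $A(\Gamma)$ associated to a finite simplicial graph $\Gamma$ is generated by the vertices of $\Gamma$, subject only to the relations that adjacent vertices commute. It acts geometrically on a CAT(0) cube complex $X(\Gamma)$, the universal cover of its Salvetti complex.

Gromov's programme \cite{Gro93} poses two problems about a class of groups: to decide which of its members are quasi-isometric to one another, and to describe all finitely generated groups that are quasi-isometric to a member. For RAAGs, work on the first problem includes \cite{BN08}, \cite{BKS08}, \cite{Hua17a}, \cite{Hua25} and \cite{Mar20}. This article is about the second.

Answers are known for several families. Besides the classical cases of free and free abelian groups, a group quasi-isometric to a product of non-abelian free groups acts geometrically on a product of trees \cite{KKL98}, \cite{Ahl02}, \cite{MSW03}, and groups quasi-isometric to tree RAAGs are understood through graph manifolds \cite{KL97}, \cite{BN08}, \cite{HP15}. The most general result is due to Huang and Kleiner \cite{HK18}: if $\mathrm{Out}(A(\Gamma))$ is finite, then every group quasi-isometric to $A(\Gamma)$ acts geometrically on a CAT(0) cube complex. Huang \cite{Hua18} improved this to commensurability under further hypotheses.

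The proof in \cite{HK18} starts from the fact that each quasi-isometry is close to a unique bijection preserving standard flats, so that the unknown group acts on a building. This fails in the presence of transvections or partial conjugations. Margolis \cite{Mar20} deals with many such RAAGs by means of the JSJ tree of cylinders, which is a quasi-isometry invariant by \cite{Pap05}. However, this tree is a point unless $\Gamma$ has a cut vertex, and its vertex groups can be as complicated as the group one started with. We replace the tree by a cube complex, in which the group is cut up until only virtually abelian pieces remain. The size of these pieces is controlled by the following invariant.

\begin{defn*}
A vertex $v$ of $\Gamma$ is \emph{tied} if some component of $\Gamma\setminus\st(v)$ contains a neighbour of every vertex of $\lk(v)$. Otherwise $v$ is \emph{loose}. We let $\lambda(\Gamma)$ be the largest number of pairwise adjacent loose vertices of $\Gamma$.
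\end{defn*}

\begin{thm}\label{thm:main}
Let $\Gamma$ be any finite simplicial graph, and let $G$ be a finitely generated group quasi-isometric to $A(\Gamma)$. Then $G$ acts cocompactly on a finite-dimensional CAT(0) cube complex such that the stabilizer of every cube is finitely generated, undistorted, and virtually abelian of rank at most $\lambda(\Gamma)$.
\end{thm}

To our knowledge, this is the first structure theorem that applies to groups quasi-isometric to an arbitrary RAAG. When $\lambda(\Gamma)=0$ the stabilizers are finite, which gives the following.

\begin{cor}\label{cor:geometric}
If every vertex of $\Gamma$ is tied, then every finitely generated group quasi-isometric to $A(\Gamma)$ acts geometrically on a CAT(0) cube complex.
\end{cor}

Suppose $\mathrm{Out}(A(\Gamma))$ is finite and $A(\Gamma)\not\cong\Z$. Then $\Gamma\setminus\st(v)$ is non-empty and connected, and every vertex of $\lk(v)$ has a neighbour in it. Thus Corollary \ref{cor:geometric} contains the cubulation theorem of Huang and Kleiner, though not their finer description of the cube complex. It also allows non-adjacent transvections, because $v$ is tied whenever $\lk(v)\subseteq\lk(w)$ for some $w\neq v$. For instance, it applies to every graph product of non-abelian free groups of finite rank, over every finite graph. Separating stars are allowed too: a pentagon and a hexagon glued along the star of a vertex have no loose vertices.

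Theorem \ref{thm:main} has algebraic consequences that require no hypothesis on $\Gamma$.

\begin{cor}\label{cor:subgroups}
Let $G$ be a finitely generated group quasi-isometric to a RAAG.
\begin{enumerate}
\item Every subgroup of $G$ either contains a non-abelian free group, or is finitely generated and virtually abelian.
\item Every subgroup of $G$ with Kazhdan's property (T) is finite.
\item $G$ has finitely many conjugacy classes of finite subgroups. If $G$ is torsion-free, it has a finite classifying space.
\end{enumerate}
\end{cor}

One cannot hope for a geometric action in general. Some crystallographic groups have none on a CAT(0) cube complex \cite{Hag14}, and the same is true of the groups quasi-isometric to $\Z^2\times F_2$ found by Leary and Minasyan \cite{LM21}. These examples exploit rotations of a Euclidean factor. We show that a single loose vertex can obstruct even a CAT(0) action.

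\begin{thm}\label{thm:noncat}
Suppose $\Gamma$ has a vertex $v$ and an induced cycle $\Lambda\subseteq\lk(v)$ of length at least five with the following property: for each component $C$ of $\Gamma\setminus\st(v)$, the vertices of $\Lambda$ that have a neighbour in $C$ are pairwise adjacent. Then $A(\Gamma)$ is quasi-isometric to a group $G$ containing the fundamental group of the unit tangent bundle of a closed hyperbolic surface. No finite index subgroup of $G$ acts geometrically on a CAT(0) space.
\end{thm}

This applies to some RAAGs with no transvections at all (Example \ref{exmp:notransv}), even though quasi-isometries of such RAAGs coarsely preserve all standard flats \cite[Theorem 1.7]{Hua17a}. It also shows that for every $k$, the rank bound in Theorem \ref{thm:main} is optimal for some graph with $\lambda(\Gamma)=k$ (Example \ref{exmp:rank}). On the other hand, tree RAAGs have loose vertices, yet groups quasi-isometric to them are virtually cocompactly cubulated; see the introduction of \cite{HK18}. We leave the following open.

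\begin{ques}
For which $\Gamma$ does every group quasi-isometric to $A(\Gamma)$ have a finite index subgroup that acts geometrically on a CAT(0) cube complex?
\end{ques}

\subsection*{Outline of the proof of Theorem \ref{thm:main}}
We identify $G$ with the vertex set of $X(\Gamma)$. The only result on quasi-isometries of RAAGs that we use is a theorem of Huang \cite{Hua17a}: for each vertex, either its star or its link is coarsely preserved. From this we obtain a locally finite, $G$-invariant family of subsets that approximate the corresponding cosets. This step follows ideas of Kapovich--Leeb \cite{KL97} and Mosher--Sageev--Whyte \cite{MSW03}.

The main difficulty is to turn these subsets into walls. There are two ways of taking the components of the complement of a neighbourhood of such a subset. In the Cayley graph of $G$, the components are permuted by $G$, but their boundaries have no reason to be coarsely convex. In $X(\Gamma)$, the components are not permuted by $G$, but we show that each boundary is coarsely a coset of a standard subgroup (Lemma \ref{lem:component}). As the radius grows, the two kinds of component interleave, and the standard subgroup can shrink only boundedly many times. At a radius where it does not shrink, we obtain a wall that has both properties (Proposition \ref{prop:walls}).

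We then apply Sageev's construction \cite{Sag95}. Cocompactness comes from the Helly property in $X(\Gamma)$, in the spirit of \cite{Sag97} and \cite{HW14}. The walls are numerous enough to force cube stabilizers to have polynomial growth. Wallspaces also appear in \cite{HK18}, where they are built from the action on the building. Coarse separation in RAAGs has recently been studied, with different aims, in \cite{BGT26}.

\subsection*{Organization of the paper}
Section \ref{sec:prelims} collects background material. In Section \ref{sec:patterns} we find the invariant families of subsets, and in Section \ref{sec:walls} we build walls from them. Theorem \ref{thm:main} is proved in Section \ref{sec:cube}, Corollary \ref{cor:subgroups} in Section \ref{sec:subgroups}, and Theorem \ref{thm:noncat} in Section \ref{sec:noncat}.

\section{Preliminaries}\label{sec:prelims}
\subsection{RAAGs and their cube complexes}
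Let $\Gamma$ be a finite simplicial graph with $n$ vertices. All subgraphs of $\Gamma$ are induced. The \emph{link} $\lk(v)$ is spanned by the neighbours of $v$, and $\st(v)$ is spanned by $v$ and $\lk(v)$. For $\Delta\subseteq\Gamma$, we let $\Delta^\perp$ be spanned by the vertices adjacent to every vertex of $\Delta$. In particular, $\emptyset^\perp=\Gamma$.

We write $X$ for the 1-skeleton of $X(\Gamma)$, which is the standard Cayley graph of $A(\Gamma)$. Its vertex set is denoted by $V$ and its path metric by $d$. For $P\subseteq V$, let $N_r(P)=\{x\in V\mid d(x,P)\leq r\}$. Two subsets are \emph{$r$-close} if their Hausdorff distance is at most $r$, and \emph{coarsely equivalent} if they are $r$-close for some $r$. We write $X\setminus P$ for the subgraph induced on $V\setminus P$, and identify its components with their vertex sets.

A subset $Q\subseteq V$ is \emph{convex} if it contains the vertices of every geodesic of $X$ with endpoints in $Q$. We use the following standard facts; see \cite{Sag95} and \cite[Section 2]{Hua17a}. The two sides of a hyperplane are convex. Finitely many pairwise intersecting convex sets have a common point (the \emph{Helly property}). A non-empty convex set $Q$ has a nearest point projection $\pi_Q:V\to Q$, and $d(x,Q)$ is the number of hyperplanes separating $x$ from $Q$. The projection takes each edge either to a vertex or to an edge dual to the same hyperplane. If a convex set $P$ meets $Q$, then $\pi_Q(P)\subseteq P$.

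Each hyperplane is labelled by a vertex of $\Gamma$, and the labels of crossing hyperplanes are adjacent. The edges dual to the same hyperplane as $(a,av)$ are the edges $(ab,abv)$ with $b\in A(\lk(v))$. If $v_1^{k_1}\cdots v_m^{k_m}$ is an expression for an element of $A(\Gamma)$ with the smallest possible number $m$ of \emph{syllables} $v_i^{k_i}$, then it spells a geodesic.

A \emph{standard coset of type $\Delta$} is a set of the form $aA(\Delta)$ with $a\in A(\Gamma)$. It is convex. The standard cosets coarsely equivalent to $aA(\Delta)$ are exactly the cosets $abA(\Delta)$ with $b\in A(\Delta^\perp)$; see \cite[Corollary 3.2 and Lemma 3.4]{Hua17a}. They form the \emph{parallel class} of $aA(\Delta)$. The map $b\mapsto abA(\Delta)$ is an isometry from $A(\Delta^\perp)$ to the parallel class with the Hausdorff metric. We thus regard each parallel class as a locally finite graph.

\begin{lem}\label{lem:convex}\leavevmode
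\begin{enumerate}
\item If $Q$ is convex and non-empty, then the convex hull of $N_r(Q)$ lies in $N_{nr}(Q)$.
\item Let $\{Q_i\}$ be a family of pairwise intersecting convex sets, all but finitely many of which contain a given vertex $o$. Then $Q=\bigcap Q_i$ is non-empty, and $\bigcap N_r(Q_i)\subseteq N_{nr}(Q)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $Q\neq\emptyset$ in (2). Let $Q'$ be the intersection of those $Q_i$ that do not contain $o$. By the Helly property, $Q'$ is non-empty and meets every $Q_i$. Hence $\pi_{Q'}(o)$ lies in every $Q_i$.

In either case, suppose that $d(x,Q)>nr$. Then there are $p>r$ hyperplanes $\hh_1,\dots,\hh_p$ with a common label that separate $x$ from $Q$. They are pairwise disjoint, and we list them in order from $x$ to $Q$. The side of $\hh_1$ containing $Q$ contains $N_r(Q)$ but not $x$, which proves (1).

For (2), let $U$ be the side of $\hh_p$ containing $x$. If $U$ met every $Q_i$, then $\pi_U(Q)$ would lie in every $Q_i$, contradicting $U\cap Q=\emptyset$. Thus some $Q_i$ is disjoint from $U$, and $d(x,Q_i)\geq p>r$.
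\end{proof}

\subsection{Stable subgraphs}
\begin{defn}
A subgraph $\Delta\subseteq\Gamma$ is \emph{stable} if for every $L\geq1$ there is a $D$ such that every $L$-bi-Lipschitz bijection of $V$ takes every standard coset of type $\Delta$ to a set that is $D$-close to a standard coset. A standard coset is \emph{stable} if its type is.
\end{defn}

This notion is due to Huang. His definition quantifies over all quasi-isometries to all RAAGs, so a subgraph that is stable in his sense is stable in ours. The next theorem rests on his work on quasiflats \cite{Hua17b}. Its two cases arise according to whether or not the smallest stable subgraph containing $v$ is a clique.

\begin{thm}[{\cite[Section 3]{Hua17a}}]\label{thm:huang}
For every vertex $v$ of a finite simplicial graph $\Gamma$, at least one of the following holds:
\begin{enumerate}
\item $\st(v)$ is stable;
\item $\lk(v)$ is stable and $\lk(v)^\perp$ is disconnected.
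\end{enumerate}
\end{thm}

Suppose $W$ is stable, $f$ is a bi-Lipschitz bijection, and $f(W)$ is coarsely equivalent to a standard coset $W'$. Then $W'$ is also stable. Indeed, for a bi-Lipschitz bijection $f'$ and $a\in A(\Gamma)$, the set $f'(aW')$ is close to the image of $W$ under $x\mapsto f'(af(x))$. All the constants involved depend only on $f$, $W$, $W'$ and the bi-Lipschitz constant of $f'$.

\subsection{The action of $G$}
If $\Gamma$ is complete, then $\lambda(\Gamma)=n$ and any group quasi-isometric to $A(\Gamma)$ is virtually $\Z^n$. In this case Theorem \ref{thm:main} holds for the action on a point. Otherwise $A(\Gamma)$ is non-amenable. Whyte \cite{Why99} showed that quasi-isometric non-amenable finitely generated groups are bi-Lipschitz equivalent. Transporting the action of $G$ on itself by left multiplication, we may therefore adopt the following.

\begin{conv}\label{conv:action}
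Until the end of Section \ref{sec:cube}, $\Gamma$ is not complete, $L\geq1$ is an integer, and $G$ acts freely and transitively on $V$ by $L$-bi-Lipschitz bijections.
\end{conv}

Let $\cG$ be the graph with vertex set $V$ whose edges are the $G$-translates of the edges of $X$. It contains $X$, and the endpoints of each of its edges are at $d$-distance at most $L$. Thus $\cG$ is a locally finite Cayley graph of $G$, and its $G$-invariant path metric $\rho$ satisfies
\[\rho\leq d\leq L\rho.\]
Neighbourhoods, closeness and convexity always refer to $d$. For $H\subseteq V$, the \emph{boundary} $\partial H$ is the set of endpoints of those edges of $\cG$ that have exactly one endpoint in $H$. Note that $\partial(V\setminus H)=\partial H$, and that $\partial(gH)=g\,\partial H$ for all $g\in G$.

\section{Patterns of standard cosets}\label{sec:patterns}
The group $G$ preserves stable cosets only up to bounded error. In this section we replace the cosets given by Theorem \ref{thm:huang} with sets that are genuinely permuted by $G$.

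\begin{defn}
A \emph{pattern} is a $G$-invariant collection $\cK$ of subsets of $V$ such that each vertex lies in only finitely many members of $\cK$, and such that for some $D_0$, every member is $D_0$-close to a standard coset. We say $\cK$ \emph{captures} $\Delta\subseteq\Gamma$ if $D_0$ can be chosen so that, in addition, every standard coset of type $\Delta$ is $D_0$-close to a member of $\cK$.
\end{defn}

A finite union of patterns is a pattern. Since $\Gamma$ has finitely many subgraphs, we can fix a constant $D$ and choose, for each $g\in G$ and each stable coset $W$, a stable coset $g_*W$ that is $D$-close to $gW$. This defines an action of $G$ on the set of parallel classes of stable cosets.

\begin{lem}\label{lem:marks}
Let $\Delta$ be stable. Suppose each standard coset $W$ of type $\Delta$ is assigned an element $s(W)$ of some fixed $G$-set, such that:
\begin{enumerate}
\item there is a constant $C$ such that $gW$ is $C$-close to $W'$ whenever $g\,s(W)=s(W')$;
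\item for each $x\in V$, the set $\{g\,s(W)\mid g\in G,\ W\text{ of type }\Delta,\ x\in gW\}$ is finite.
\end{enumerate}
Then some pattern captures $\Delta$.
\end{lem}
\begin{proof}
For each $s$ of the form $g\,s(W)$, let $K_s$ be the union of all the sets $gW$ with $g\,s(W)=s$. Then $gK_s=K_{gs}$, and by (2) each vertex lies in finitely many $K_s$. If $g\,s(W)=g's(W')$, then applying (1) to $(g')^{-1}g$ shows that $gW$ and $g'W'$ are $LC$-close. Hence $K_s$ is $LC$-close to each set $gW$ in the union defining it, and so is $(LC+D)$-close to a standard coset. In particular, $K_{s(W)}$ is $LC$-close to $W$.
\end{proof}

\begin{lem}\label{lem:stars}
If $\st(v)$ is stable, then some pattern captures $\st(v)$.
\end{lem}
\begin{proof}
For $W$ of type $\st(v)$, let $s(W)$ be its parallel class. This consists of $W$ alone, since $\st(v)^\perp=\emptyset$. Thus $g\,s(W)=s(W')$ implies $g_*W=W'$, which gives condition (1) of Lemma \ref{lem:marks}. If $x\in gW$, then $g_*W$ is one of the finitely many standard cosets that meet $N_D(x)$, which gives condition (2).
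\end{proof}

In the second case of Theorem \ref{thm:huang}, the parallel class is infinite. We locate a coset inside its class using ends, as one does for quasi-actions on bushy trees \cite{MSW03}.

\begin{lem}\label{lem:links}
If $\lk(v)$ is stable and $\lk(v)^\perp$ is disconnected, then some pattern captures $\lk(v)$.
\end{lem}
\begin{proof}
Let $\cP$ be a parallel class of stable cosets and let $g\in G$. The map $g_*:\cP\to g\cP$ is a quasi-isometry whose constants depend only on $L$ and $D$, and $(gg')_*$ is at bounded distance from $g_*g'_*$. Hence $G$ acts on the set of pairs $(\cP,\Omega)$, where $\Omega$ is a set of ends of the graph $\cP$.

We say $\Omega$ is \emph{$r$-cut at} $W\in\cP$ if it is the union of the sets of ends of some of the components of $\cP\setminus B(W,r)$, where $B(W,r)$ is the closed ball in $\cP$. For given $W$ and $r$, there are finitely many such $\Omega$.

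Let $W=aA(\lk(v))$, and identify its parallel class $\cP$ with the Cayley graph of $A(\lk(v)^\perp)$ so that $W$ corresponds to $1$. The vertex $v$ is isolated in $\lk(v)^\perp$, so $\langle v\rangle$ is a free factor and the edge $(1,v)$ separates $\cP$. Let $\Omega(W)$ be the set of ends on the side containing $v$, and set $s(W)=(\cP,\Omega(W))$.

We claim that if $\Omega(W)$ is $r$-cut at $W_1\in\cP$, then $W_1$ is $(r+1)$-close to $W$. If not, the ball $B=B(W_1,r)$ contains neither $1$ nor $v$. Choose a vertex $w\neq v$ of $\lk(v)^\perp$. The rays $(v^{-k})_{k\geq0}$ and $(w^k)_{k\geq0}$ enter different components of $\cP\setminus\{1\}$. As $B$ is connected, it misses one of them. Similarly, $B$ misses one of the rays $(v^{k+1})_{k\geq0}$ and $(vw^k)_{k\geq0}$. The component of $\cP\setminus B$ containing the edge $(1,v)$ therefore has an end outside $\Omega(W)$ and an end in $\Omega(W)$. This is a contradiction, proving the claim.

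The set $\Omega(W)$ is $0$-cut at $W$, and the maps $g_*$ are uniform quasi-isometries. So there is an $R$, independent of $g$ and $W$, such that $g\Omega(W)$ is $R$-cut at $g_*W$. If $g\,s(W)=s(W')$, the claim shows that $g_*W$ is $(R+1)$-close to $W'$. This gives condition (1) of Lemma \ref{lem:marks}. If $x\in gW$, then there are finitely many possibilities for $g_*W$, and for each of these there are finitely many possibilities for $g\Omega(W)$. This gives condition (2).
\end{proof}

\section{Walls with convex boundary}\label{sec:walls}
In this section we use a pattern to produce a $G$-invariant family of subsets whose boundaries are close to standard cosets. We begin with a lemma that does not involve $G$. The case where $t=0$ and $W$ has type $\st(v)$ appears in Huang's study of branches in RAAGs of type II \cite{Hua25}. It is essential for us to allow every $t$.

\begin{lem}\label{lem:component}
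Let $W$ be a standard coset, let $t\geq0$ be an integer, and let $E$ be a component of $X\setminus N_t(W)$. Then $\pi_W(E)$ is a standard coset, and each of its points is at distance $t+1$ from a point of $E$.
\end{lem}
\begin{proof}
Write $\pi=\pi_W$. After translating, we may assume that $W=A(\Delta)$ and $1\in\pi(E)$. Left multiplication by $A(\Delta)$ commutes with $\pi$ and permutes the components of $X\setminus N_t(W)$. Let $S\leq A(\Delta)$ be the stabilizer of $E$. Then $S\subseteq\pi(E)$.

Suppose an edge of $E$ projects to an edge $(p,pu)$, where $u$ is a vertex of $\Delta$. The two edges are dual to the same hyperplane, so the first has the form $(pb,pbu)$ with $b\in A(\lk(u))$. The element $pup^{-1}\in A(\Delta)$ takes $pb$ to $pub=pbu$. As both of these vertices lie in $E$, we have $pup^{-1}\in S$. It follows that if one of $p$ and $pu$ lies in $S$, then so does the other, and so does $u$.

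Since $E$ is connected, induction along paths now shows that $\pi(E)=S$, and that $S$ is generated by vertices of $\Delta$. Finally, following a geodesic from $E$ to $W$, we find a point of $E$ at distance exactly $t+1$ from its projection. The group $S$ preserves $E$ and is transitive on $\pi(E)$, which proves the last assertion.
\end{proof}

\begin{prop}\label{prop:walls}
Let $\cK$ be a pattern, and let $D_0$ be an integer such that every member of $\cK$ is $D_0$-close to a standard coset. Then there are integers $M$ and $T$, and a $G$-invariant family $\cH$ of non-empty proper subsets of $V$, such that the following hold.
\begin{enumerate}
\item Each vertex lies in $\partial H$ for only finitely many $H\in\cH$.
\item For each $H\in\cH$, the boundary $\partial H$ is $M$-close to a standard coset.
\item Suppose $W$ is a standard coset that is $D_0$-close to a member of $\cK$, and $d(x,W)>T$. Let $E$ and $E'$ be the components containing $x$ of $X\setminus W$ and $X\setminus N_T(W)$ respectively. Then there is an $H\in\cH$ with $E'\subseteq H\subseteq E$ such that
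\[\pi_W(E')\subseteq N_M(\partial H)\quad\text{and}\quad\partial H\subseteq N_M(\pi_W(E)).\]
\end{enumerate}
\end{prop}
\begin{proof}
We define radii and constants by
\begin{gather*}
t_0=0,\qquad r_j=t_j+D_0+L,\qquad t_{j+1}=Lr_j+D_0,\\
T=t_{2n+2},\qquad M_0=T+2L,\qquad M=(2L+1)M_0.
\end{gather*}
A \emph{$j$-piece} of $K\in\cK$ is the vertex set of a component of the subgraph of $\cG$ induced on $\{y\mid\rho(y,K)>r_j\}$. Each $g\in G$ takes $j$-pieces of $K$ to $j$-pieces of $gK$. A \emph{$j$-component} of a standard coset $W$ is a component of $X\setminus N_{t_j}(W)$.

Suppose $W$ is $D_0$-close to $K$ and $j\leq 2n+1$. We claim the following.
\begin{enumerate}[label=(\alph*)]
\item Each $j$-piece $H$ of $K$ lies in a $j$-component $F$ of $W$, and $\partial H\subseteq N_{M_0}(\pi_W(F))$.
\item Each $(j+1)$-component $F$ of $W$ lies in a $j$-piece $H$ of $K$, and $\pi_W(F)\subseteq N_{M_0}(\partial H)$.
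\end{enumerate}

For (a), each $y\in H$ satisfies $d(y,W)>r_j-D_0=t_j+L$. An edge of $\cG$ in $H$ can thus be replaced by a path in $X$, of length at most $L$, that avoids $N_{t_j}(W)$. So $H$ lies in a $j$-component $F$. Every point of $\partial H$ is within distance $L$ of some $y\in H$ with $\rho(y,K)\leq r_j+1$. For such $y$ we have $d(y,\pi_W(y))\leq L(r_j+1)+D_0\leq T+L$, which proves (a).

For (b), each $y\in F$ satisfies $d(y,K)>Lr_j$, and so $\rho(y,K)>r_j$. As $X\subseteq\cG$, the set $F$ lies in a $j$-piece $H$. A point of $\pi_W(F)$ lies outside $H$ by (a), and lies within distance $T+1$ of $F\subseteq H$ by Lemma \ref{lem:component}. It is therefore within distance $T+1$ of $\partial H$. This proves (b).

We let $\cH$ consist of all sets $H$ that are $j$-pieces of members of $\cK$ for some $j\leq2n$, and have the property that $\partial(gH)$ is $M$-close to a standard coset for \emph{every} $g\in G$. This family is $G$-invariant and satisfies (2). If $H$ is a $j$-piece of $K$ and $y\in\partial H$, then $\rho(y,K)\leq r_j+1$, and $H$ contains $y$ or one of its neighbours in $\cG$. For given $y$, this leaves finitely many choices for $j$, $K$ and $H$, so (1) holds.

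Now let $W$ and $x$ be as in (3), with $W$ being $D_0$-close to $K\in\cK$. Let $E_j$ be the $j$-component of $W$ containing $x$, and let $H_j$ be the $j$-piece of $K$ containing $x$. By (a) and (b),
\[E=E_0\supseteq H_0\supseteq E_1\supseteq H_1\supseteq\dots\supseteq H_{2n+1}\supseteq E_{2n+2}=E'.\]
By Lemma \ref{lem:component}, the sets $\pi_W(E_0)\supseteq\pi_W(E_2)\supseteq\dots\supseteq\pi_W(E_{2n+2})$ form a chain of $n+2$ standard cosets. A strict inclusion of standard cosets gives a strict inclusion of their types. Hence $\pi_W(E_j)=\pi_W(E_{j+2})$ for some $j\leq2n$. Applying (a) to $H_j$ and (b) to $E_{j+2}$, we obtain
\begin{equation}\label{eqn:stall}
\partial H_j\subseteq N_{2M_0}(\partial H_{j+1}).
\end{equation}

We show that $H_j\in\cH$. Given $g\in G$, choose a standard coset $W'$ that is $D_0$-close to $gK$. By (a), the piece $gH_{j+1}$ lies in a $(j+1)$-component $F$ of $W'$. By (b), $F$ lies in a $j$-piece of $gK$. This piece contains $gH_{j+1}$, so it is $gH_j$. Thus (a), (b) and \eqref{eqn:stall} give
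\[\pi_{W'}(F)\subseteq N_{M_0}(\partial(gH_j))\quad\text{and}\quad\partial(gH_j)\subseteq N_{2LM_0}(\partial(gH_{j+1}))\subseteq N_M(\pi_{W'}(F)).\]
Since $\pi_{W'}(F)$ is a standard coset by Lemma \ref{lem:component}, we conclude that $H_j\in\cH$. The inclusions required in (3) hold for $H=H_j$ by (a) and (b), because $E'\subseteq E_{j+1}$ and $E_j\subseteq E$.
\end{proof}

The boundaries of the sets in $\cH$ themselves form a pattern. We use this to capture the links of all tied vertices. For each vertex $v$ of $\Gamma$, we set
\[\Delta_v:=\begin{cases}\lk(v)&\text{if $v$ is tied,}\\ \st(v)&\text{if $v$ is loose.}\end{cases}\]

\begin{cor}\label{cor:capture}
There is a pattern that captures $\Delta_v$ for every vertex $v$ of $\Gamma$.
\end{cor}
\begin{proof}
It suffices to treat each $v$ separately. Suppose the second case of Theorem \ref{thm:huang} holds. Then $\lk(v)^\perp$ contains a vertex other than $v$. This vertex lies outside $\st(v)$, so $v$ is tied and Lemma \ref{lem:links} applies. Otherwise $\st(v)$ is stable, and is captured by a pattern $\cK$ by Lemma \ref{lem:stars}. We are done unless $v$ is tied.

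Assume therefore that a component $C$ of $\Gamma\setminus\st(v)$ contains a neighbour of each vertex of $\lk(v)$. We apply Proposition \ref{prop:walls} to $\cK$, with $D_0$ large enough to witness that $\cK$ captures $\st(v)$. Given $a\in A(\Gamma)$, let $W=aA(\st(v))$ and $x=ac^{T+1}$, where $c$ is a vertex of $C$. Let $E$, $E'$ and $H$ be as in part (3) of the proposition.

If $c_1$ and $c_2$ are adjacent vertices of $C$, then $ac_1^ic_2^j$ is at distance $|i|+|j|$ from $W$. Hence $ac_1^{T+1}$ and $ac_2^{T+1}$ are joined in $X\setminus N_T(W)$, via $ac_1^{T+1}c_2^{T+1}$. It follows that $E'$ contains $ac_1^{T+1}$ for every vertex $c_1$ of $C$. Each vertex $u$ of $\lk(v)$ is adjacent to some such $c_1$. Then $ac_1^{T+1}u=auc_1^{T+1}$ lies in $E'$ and projects to $au$. As $\pi_W(E')$ is a standard coset containing $a$, it contains $aA(\lk(v))$.

On the other hand, if a hyperplane labelled $v$ crosses $W$, then all its dual edges lie in $W$. So no edge of $E$ projects to an edge labelled $v$, and $\pi_W(E)\subseteq aA(\lk(v))$. Therefore $\partial H$ is $M$-close to $aA(\lk(v))$, and the pattern $\{\partial H\mid H\in\cH\}$ captures $\lk(v)$.
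\end{proof}

\section{Constructing the cube complex}\label{sec:cube}
We now prove Theorem \ref{thm:main}. We fix a pattern $\cK$ as in Corollary \ref{cor:capture}, and an integer $D_0$ witnessing that it captures every $\Delta_v$. Let $\cH$, $M$ and $T$ be given by Proposition \ref{prop:walls}.

A \emph{wall} is a partition $\{H,V\setminus H\}$ with $H\in\cH$, and its two parts are its \emph{sides}. Let $\omega(x,y)$ be the number of walls separating $x$ from $y$. This is finite by Proposition \ref{prop:walls}(1), since a path from $x$ to $y$ meets the boundary of every such wall.

\subsection*{Counting walls}
We first show that there are enough walls to detect everything except the powers of loose generators.

\begin{lem}\label{lem:count}
There is a constant $C$ with the following property. Let $x,y\in V$, and write $y=xv_1^{k_1}\cdots v_m^{k_m}$ in $A(\Gamma)$ with $m$ minimal. Then both $m$ and $\sum_{v_i\text{ tied}}|k_i|$ are at most $C(\omega(x,y)+1)$.
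\end{lem}
\begin{proof}
Let $\gamma$ be the geodesic from $x$ to $y$ spelled by this expression, and fix a vertex $v$ of $\Gamma$. If $v$ is tied, let $e_1,\dots,e_p$ be all the edges of $\gamma$ labelled $v$, in order. If $v$ is loose, let $e_1,\dots,e_p$ consist of one edge from each syllable that is a power of $v$, in order. It suffices to show that
\begin{equation}\label{eqn:count}
p\leq T+1+(2M+2)\,\omega(x,y).
\end{equation}

Let $\hh_i$ be the hyperplane dual to $e_i$; these hyperplanes are distinct and pairwise disjoint. Let $W_i$ be the standard coset of type $\Delta_v$ containing the initial vertex of $e_i$. It contains an endpoint of every edge dual to $\hh_i$, so every path from $x$ to $y$ in $X$ meets $W_i$.

We claim that $\hh_k$ does not cross $W_i$ when $k\neq i$. If $v$ is tied, this is because $W_i$ has no edge labelled $v$. Suppose $v$ is loose and $\hh_k$ crosses $W_i$. Then $e_k$ lies in $W_i$, so by convexity the segment of $\gamma$ between $e_i$ and $e_k$ is labelled by vertices of $\st(v)$. We can then merge two syllables, contradicting the minimality of $m$.

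It follows from the claim that $d(x,W_i)\geq i-1$ and $d(W_i,W_k)\geq|i-k|-1$. For each $i\geq T+2$, Proposition \ref{prop:walls}(3) gives a set $H_i\in\cH$ such that $x\in H_i$, $\partial H_i\subseteq N_M(W_i)$, and $H_i$ lies in a component of $X\setminus W_i$. In particular, $y\notin H_i$. If $H_i$ and $H_k$ determine the same wall, they have the same non-empty boundary. Then $d(W_i,W_k)\leq2M$, and so $|i-k|\leq2M+1$. Thus each wall arises from at most $2M+2$ indices, which proves \eqref{eqn:count}.
\end{proof}

\subsection*{The dual complex}
Fix $o\in V$. We recall the construction of the dual cube complex $Y$ \cite{Sag95}, \cite{Nic04}, \cite{CN05}. A vertex of $Y$ is a choice of one side of every wall, such that any two chosen sides intersect and all but finitely many contain $o$. Two vertices are adjacent if they differ on exactly one wall. A $k$-cube consists of $2^k$ vertices that agree on all but $k$ walls. The complex $Y$ is CAT(0), and $G$ acts on it. Choosing the sides that contain a given point defines an equivariant map $V\to Y$, and the combinatorial distance between the images of $x$ and $y$ is $\omega(x,y)$.

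\begin{prop}\label{prop:cocompact}
There are finitely many $G$-orbits of cubes in $Y$. If $G_c$ is the stabilizer of a cube $c$, then the orbit $G_c\,o$ is coarsely equivalent to a convex subset of $V$.
\end{prop}
\begin{proof}
For each wall, choose a standard coset $W$ that is $M$-close to its boundary, and let $Z$ be the convex hull of $N_M(W)$. If $H$ is either side of the wall, Lemma \ref{lem:convex}(1) gives
\[\partial H\subseteq Z\subseteq N_{(n+1)M}(\partial H).\]
We set $\widehat H=H\cup Z$. This set is convex: a geodesic of $X$ can only leave or enter $\widehat H$ through a vertex of $Z$, and $Z$ is convex. Every point of $\widehat H$ is within $\rho$-distance $R:=(n+1)M+1$ of $H$.

For a cube $c$ of $Y$, let $\cS(c)$ be the set of sides chosen by at least one vertex of $c$. This set determines $c$. We define
\[Q_c=\bigcap_{H\in\cS(c)}\widehat H\qquad\text{and}\qquad B_c=\{x\in V\mid\rho(x,H)\leq R\text{ for all }H\in\cS(c)\}.\]
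The set $Q_c$ is convex, while the sets $B_c$ satisfy $gB_c=B_{gc}$.

Two elements of $\cS(c)$ are either the two sides of one wall, or are both chosen by some vertex of $c$. In either case, the corresponding sets $\widehat H$ intersect. Moreover, all but finitely many elements of $\cS(c)$ contain $o$. Lemma \ref{lem:convex}(2) therefore gives
\[\emptyset\neq Q_c\subseteq B_c\subseteq N_{nLR}(Q_c).\]

Let $\mathcal{F}$ be the set of cubes $c$ with $o\in B_c$. By Proposition \ref{prop:walls}(1), all but finitely many walls have boundary at $\rho$-distance greater than $R$ from $o$. For such a wall and any $c\in\mathcal{F}$, only the side containing $o$ can belong to $\cS(c)$. Hence $\mathcal{F}$ is finite. As $B_c\neq\emptyset$ and $G$ is transitive on $V$, every cube has a translate in $\mathcal{F}$. This proves the first assertion.

If $go\in B_c$, then $g^{-1}c\in\mathcal{F}$. If $g^{-1}c=(g')^{-1}c$, then $go$ and $g'o$ lie in the same $G_c$-orbit. Thus $B_c$ is a finite union of $G_c$-orbits. Since $\rho$ is $G$-invariant, $G_c\,o$ is coarsely equivalent to $B_c$, and hence to $Q_c$.
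\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:cocompact}, the complex $Y$ is finite-dimensional and the action of $G$ is cocompact. Let $c$ be a cube. Since $G_c\,o$ is coarsely equivalent to a convex set, any two of its points are joined by a sequence of orbit points with uniformly bounded steps, whose length is at most linear in the distance between them. Hence $G_c$ is finitely generated and undistorted, and its orbit map is a quasi-isometric embedding into $X(\Gamma)$.

The group $G_c$ has bounded orbits in $Y$, so $\omega$ is bounded on pairs of points of $G_c\,o$. By Lemma \ref{lem:count}, there is an $m$ such that any two points of $G_c\,o$ are joined by a geodesic of $X$ with at most $m$ syllables, and with at most $m$ edges labelled by tied vertices.

The bound on syllables shows that at most $(2nr+1)^m$ points of $G_c\,o$ lie within distance $r$ of $o$. So $G_c$ has polynomial growth, and is virtually nilpotent by Gromov's theorem \cite{Gro81}. Pauls \cite{Pau01} proved that a non-abelian simply connected nilpotent Lie group admits no quasi-isometric embedding into a CAT(0) space. Applying this to the Mal'cev completion of a torsion-free nilpotent subgroup of finite index, we see that $G_c$ is virtually $\Z^k$ for some $k$.

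Finally, let $X_0$ be the restriction quotient of $X(\Gamma)$ dual to the hyperplanes with loose labels; see \cite[Section 2.3]{CS11}. This is a CAT(0) cube complex of dimension at most $\lambda(\Gamma)$. The quotient map changes combinatorial distances between points of $G_c\,o$ by at most $m$. Thus $\Z^k$ quasi-isometrically embeds in $X_0$. The asymptotic dimension of a finite-dimensional CAT(0) cube complex is at most its dimension \cite{Wri12}, so $k\leq\lambda(\Gamma)$.
\end{proof}

If $\lambda(\Gamma)=0$, then the action on $Y$ has finite stabilizers and finitely many orbits of cubes. Hence $Y$ is locally finite and the action is geometric. This proves Corollary \ref{cor:geometric}.

\section{Subgroups}\label{sec:subgroups}
In this section we prove Corollary \ref{cor:subgroups}. Let $G$ be quasi-isometric to $A(\Gamma)$, and let $Y$ be a cube complex as in Theorem \ref{thm:main}. A subgroup is \emph{elliptic} if it fixes a point of $Y$. Every elliptic subgroup is conjugate into one of finitely many undistorted, finitely generated, virtually abelian subgroups. Since $Y$ is a complete CAT(0) space, finite subgroups are elliptic. It follows that they fall into finitely many conjugacy classes.

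We fix a word metric on $G$, and let $\tau(g)=\lim_{k\to\infty}|g^k|/k$ denote the translation number of $g$. It is invariant under conjugation.

\begin{lem}\label{lem:abelian}
There is an $\varepsilon>0$ such that $\tau(g)\geq\varepsilon$ for every $g\in G$ of infinite order. Every abelian subgroup of $G$ is finitely generated.
\end{lem}
\begin{proof}
For elliptic $g$, the bound holds because it holds in each of finitely many undistorted virtually abelian subgroups. If $g$ is not elliptic, then by \cite{Hag23} it translates a combinatorial geodesic in the cubical subdivision of $Y$ by a positive integer. The bound follows because orbit maps are Lipschitz.

Let $B\leq G$ be abelian. Its torsion subgroup $B_0$ is finite, as finite subgroups of $G$ have bounded order. The rank of a free abelian subgroup of $G$ is at most the asymptotic dimension of $G$, which is finite by \cite{Wri12}. So $B/B_0$ is a subgroup of finite-dimensional $\mathbb{Q}^r=B\otimes\mathbb{Q}$. The function $\tau$ is subadditive and homogeneous on $B$, so it induces a seminorm on $\mathbb{Q}^r$. This is bounded above by a multiple of the Euclidean norm, and is at least $\varepsilon$ on non-zero elements of $B/B_0$. Hence $B/B_0$ is discrete in $\R^r$, and is finitely generated.
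\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subgroups}]
(1) Suppose $S\leq G$ contains no non-abelian free group. The Tits alternative of Caprace and Sageev for actions on finite-dimensional CAT(0) cube complexes \cite[Section 1.5]{CS11} says that, after passing to a finite index subgroup, $S$ has a normal subgroup $N$ such that $S/N$ is abelian and every finitely generated subgroup of $N$ is elliptic.

There is an $m$ such that every elliptic subgroup has a normal abelian subgroup that has index dividing $m$ and is generated by at most $m$ elements. The $m$th powers of elements of $N$ therefore commute, and generate an abelian normal subgroup $N^m$ of $S$. Every finitely generated subgroup of $N/N^m$ has order at most $m^{m+1}$, so $N/N^m$ is finite. The centralizer of $N/N^m$ in $S/N^m$ is nilpotent and has finite index. Thus $S$ is virtually solvable.

By a theorem of Mal'cev, a solvable group whose abelian subgroups are finitely generated is polycyclic \cite[Chapter 2]{Seg83}. So $S$ is virtually polycyclic by Lemma \ref{lem:abelian}. Conner \cite{Con00} proved that a solvable group of finite virtual cohomological dimension is virtually $\Z^k$ if it has a left-invariant metric for which the translation numbers of infinite order elements are bounded away from zero. By Lemma \ref{lem:abelian} again, $S$ is finitely generated and virtually abelian.

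(2) A group with property (T) fixes a point whenever it acts on a finite-dimensional CAT(0) cube complex \cite{NR97}. A subgroup of $G$ with property (T) is therefore virtually abelian, and hence finite.

(3) The first assertion was shown above. If $G$ is torsion-free, then each cell stabilizer in the cubical subdivision of $Y$ is the fundamental group of a closed flat manifold. Thus $G$ acts on a contractible complex with finitely many orbits of cells, and each stabilizer fixes its cell pointwise and has a finite classifying space. It follows that $G$ has a finite classifying space \cite[Section 7.3]{Geo08}.
\end{proof}

\section{Groups that are not CAT(0)}\label{sec:noncat}
We conclude by proving Theorem \ref{thm:noncat}. We use the well-known fact that a central extension with bounded Euler class is quasi-isometric to a product \cite{Ger92}, together with the method of gluing quasi-isometries along trees of spaces from \cite{CM17} and \cite{Mar20}. The surface comes from the following construction of Servatius, Droms and Servatius \cite{SDS89}.

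\begin{lem}\label{lem:surface}
If $\Lambda$ is a cycle of length $m\geq5$, then a finite index subgroup of $A(\Lambda)$ retracts onto the fundamental group $\Sigma$ of a closed orientable hyperbolic surface.
\end{lem}
\begin{proof}
Let $J$ be a circle with two vertices and two edges, and let $I\subseteq J$ be a closed edge. Consider the cover of the Salvetti complex corresponding to the kernel of $A(\Lambda)\to(\Z/2)^m$. It is the subcomplex of $J^m$ formed by the cubes whose non-constant coordinates are indexed by a clique of $\Lambda$. Folding $J$ onto $I$ retracts this cover onto its intersection with $I^m$. The intersection is the quotient of the Davis complex of the right-angled Coxeter group on $\Lambda$ by its commutator subgroup. As this Coxeter group is generated by the reflections in the sides of a right-angled hyperbolic $m$-gon, the quotient is a closed orientable hyperbolic surface.
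\end{proof}

Realize $\Sigma$ as a Fuchsian group, and let $\widetilde\Sigma$ be its preimage in the universal cover of $\mathrm{PSL}_2(\R)$. This is the fundamental group of the unit tangent bundle of the surface. It acts on $\R$, and the kernel of $\widetilde\Sigma\to\Sigma$ is generated by the central element $z:t\mapsto t+1$. The translation number $q:\widetilde\Sigma\to\R$ of this action satisfies
\[q(z\alpha)=q(\alpha)+1,\qquad q(\alpha^k)=kq(\alpha),\qquad|q(\alpha\beta)-q(\alpha)-q(\beta)|\leq1.\]
It takes integer values, because every element of $\Sigma$ fixes a point of the circle. Consequently, every cyclic subgroup of $\Sigma$ lifts to a subgroup of $\widetilde\Sigma$ on which $q$ vanishes.

In every finite index subgroup of $\widetilde\Sigma$, some non-trivial power of $z$ is a product of commutators, since the Euler number is non-zero. The centralizer of a hyperbolic isometry of a CAT(0) space has a homomorphism to $\R$ that is non-zero on that isometry \cite[II.6.8]{BH99}. Therefore:
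\begin{itemize}
\item[$(*)$] whenever a finite index subgroup of $\widetilde\Sigma$ acts on a CAT(0) space by semisimple isometries, its intersection with $\langle z\rangle$ fixes a point.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:noncat}]
For a component $C$ of $\Gamma\setminus\st(v)$, let $\Delta_C\subseteq\lk(v)$ be spanned by the vertices that have a neighbour in $C$. Then $A(\Gamma)$ is the fundamental group of a star-shaped graph of groups with central vertex group $\langle v\rangle\times A(\lk(v))$, leaf groups $A(C\cup\Delta_C)$, and edge groups $A(\Delta_C)$.

Let $r:A(\Gamma)\to A(\Lambda)$ be the retraction that kills the other generators. Let $A_0\leq A(\Lambda)$ be the subgroup given by Lemma \ref{lem:surface}, and set $A'=r^{-1}(A_0)$. The central vertex group surjects onto $A(\Lambda)$ under $r$, and each leaf group has the same image as its edge group. Counting double cosets, we see that the induced decomposition of the finite index subgroup $A'$ is again star-shaped. Its central vertex group is $\Z\times P$, where $P=A'\cap A(\lk(v))$. Its leaf groups $U_j$ and edge groups $B_j\leq P$ are finitely generated, and each $B_j$ lies in a conjugate of some $A(\Delta_C)$.

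Composing $r$ with the retraction $A_0\to\Sigma$ gives a retraction $\theta:P\to\Sigma$. By hypothesis each $r(B_j)$ is abelian, so $\theta(B_j)$ is cyclic. Let $\widetilde P$ be the pullback of $\widetilde\Sigma\to\Sigma$ along $\theta$. This is a central extension of $P$ by $\langle z\rangle$, and it contains $\widetilde\Sigma$. We write $\alpha\mapsto\bar\alpha$ for the projection to $P$, and pull $q$ back to $\widetilde P$. Each $B_j$ lifts to a subgroup of $\widetilde P$ on which $q$ vanishes, and we identify $B_j$ with this lift. We define $G$ by replacing the central vertex group $\Z\times P$ with $\widetilde P$. Then $G$ contains $\widetilde\Sigma$. Geometric actions are semisimple, so by $(*)$ no finite index subgroup of $G$ acts geometrically on a CAT(0) space.

It remains to show that $G$ is quasi-isometric to $A'$. The properties of $q$ imply that
\[\varphi:\widetilde P\to\Z\times P,\qquad\varphi(\alpha)=(q(\alpha),\bar\alpha)\]
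is a bi-Lipschitz bijection that restricts to the identity on each $B_j$. Choose a left transversal for $B_j$ in $P$. Its preimage in $\widetilde P$ is a transversal for $B_j$, which $\varphi$ takes bijectively to a transversal for $B_j$ in $\Z\times P$. For $\alpha\in\widetilde P$ and $b\in B_j$, the elements $\varphi(\alpha b)$ and $\varphi(\alpha)b$ differ by at most $1$ in the $\Z$-coordinate, and agree in the $P$-coordinate. Thus $\varphi$ induces a bijection between cosets of $B_j$, and on each coset it is within distance $1$ of a \emph{translation}, that is, a map of the form $gb\mapsto g'b$ for $b\in B_j$.

We model $G$ and $A'$ by trees of spaces. Each has one Cayley graph for every coset of a vertex group. For every group element $g$ and every $j$, a connecting edge joins the copy of $g$ in the central coset to the copy of $g$ in $gU_j$. These graphs are quasi-isometric to $G$ and $A'$ respectively.

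We define a bijection $\Phi$ between their vertex sets, starting with $\varphi$ on $\widetilde P$ and working outwards through the Bass--Serre tree. Suppose $\Phi$ has been defined on a vertex space, and matches an edge coset $gB_j$ in it with $g'B_j$, to within distance $1$ of the translation $gb\mapsto g'b$. On the vertex space at the other end of this edge, we define $\Phi$ by $gx\mapsto g'x$ if it is a coset of $U_j$, and by $gx\mapsto g'\varphi(x)$ if it is a coset of $\widetilde P$. This map restricts to the given translation on $gB_j$. It matches the remaining edge cosets bijectively, each to within distance $1$ of a translation, so the construction continues.

The resulting bijection $\Phi$ is uniformly bi-Lipschitz on vertex spaces. Both $\Phi$ and $\Phi^{-1}$ take the endpoints of each connecting edge to points a uniformly bounded distance apart. Hence $\Phi$ is a quasi-isometry.
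\end{proof}

\begin{exmp}\label{exmp:notransv}
Let $\Gamma_1$ be the cone over a pentagon $\Lambda$, with cone vertex $v$. Form $\Gamma$ by attaching a new pentagon at each of the five vertices of $\Lambda$. Each component of $\Gamma\setminus\st(v)$ is adjacent to a single vertex of $\Lambda$, so Theorem \ref{thm:noncat} applies.

No star other than that of $v$ contains $\Lambda=\lk(v)$. Any vertex $u\neq v$ lies on an attached pentagon, and no star other than that of $u$ contains both neighbours of $u$ on this pentagon. Thus $A(\Gamma)$ has no transvections. It is one-ended and does not split as a direct product, yet it is quasi-isometric to a group that is not virtually CAT(0).
\end{exmp}

\begin{exmp}\label{exmp:rank}
Let $\Gamma_k$ be the join of $k$ copies of the graph $\Gamma_1$ above. Its loose vertices are the $k$ cone vertices, so $\lambda(\Gamma_k)=k$. By Theorem \ref{thm:noncat}, $A(\Gamma_1)$ is quasi-isometric to a group $G$ containing $\widetilde\Sigma$, and so $A(\Gamma_k)$ is quasi-isometric to $G^k$. Automorphisms of a finite-dimensional CAT(0) cube complex are semisimple \cite{Bri99}. In any action of $G^k$ on such a complex, each of the $k$ copies of $z$ therefore fixes a point by $(*)$. As these elements commute, they have a common fixed point. Thus some cube stabilizer contains $\Z^k$, and the bound in Theorem \ref{thm:main} is attained.
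\end{exmp}

\begin{thebibliography}{MSW03}
\bibitem[Ahl02]{Ahl02} A. R. Ahlin, \emph{The large scale geometry of products of trees}, Geom. Dedicata 92 (2002).
\bibitem[BGT26]{BGT26} O. Bensaid, A. Genevois and R. Tessera, \emph{Coarse separation and splittings in right-angled Artin groups}, arXiv:2603.24706.
\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[BKS08]{BKS08} M. Bestvina, B. Kleiner and M. Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).
\bibitem[BN08]{BN08} J. A. Behrstock and W. D. Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. 141 (2008).
\bibitem[Bri99]{Bri99} M. R. Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem[CM17]{CM17} C. H. Cashen and A. Martin, \emph{Quasi-isometries between groups with two-ended splittings}, Math. Proc. Cambridge Philos. Soc. 162 (2017).
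\bibitem[CN05]{CN05} I. Chatterji and G. Niblo, \emph{From wall spaces to CAT(0) cube complexes}, Internat. J. Algebra Comput. 15 (2005).
\bibitem[Con00]{Con00} G. R. Conner, \emph{Discreteness properties of translation numbers in solvable groups}, J. Group Theory 3 (2000).
\bibitem[CS11]{CS11} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).
\bibitem[Geo08]{Geo08} R. Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.
\bibitem[Ger92]{Ger92} S. M. Gersten, \emph{Bounded cocycles and combings of groups}, Internat. J. Algebra Comput. 2 (1992).
\bibitem[Gro81]{Gro81} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).
\bibitem[Gro93]{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem[Hag14]{Hag14} M. F. Hagen, \emph{Cocompactly cubulated crystallographic groups}, J. Lond. Math. Soc. 90 (2014).
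\bibitem[Hag23]{Hag23} F. Haglund, \emph{Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'ebec 47 (2023).
\bibitem[HK18]{HK18} J. Huang and B. Kleiner, \emph{Groups quasi-isometric to right-angled Artin groups}, Duke Math. J. 167 (2018).
\bibitem[HP15]{HP15} M. F. Hagen and P. Przytycki, \emph{Cocompactly cubulated graph manifolds}, Israel J. Math. 207 (2015).
\bibitem[Hua17a]{Hua17a} J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017), 3467--3537.
\bibitem[Hua17b]{Hua17b} J. Huang, \emph{Top-dimensional quasiflats in CAT(0) cube complexes}, Geom. Topol. 21 (2017).
\bibitem[Hua18]{Hua18} J. Huang, \emph{Commensurability of groups quasi-isometric to RAAGs}, Invent. Math. 213 (2018).
\bibitem[Hua25]{Hua25} J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups II: several infinite out cases}, Groups Geom. Dyn. 19 (2025).
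\bibitem[HW14]{HW14} G. C. Hruska and D. T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).
\bibitem[KKL98]{KKL98} M. Kapovich, B. Kleiner and B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).
\bibitem[KL97]{KL97} M. Kapovich and B. Leeb, \emph{Quasi-isometries preserve the geometric decomposition of Haken manifolds}, Invent. Math. 128 (1997).
\bibitem[LM21]{LM21} I. J. Leary and A. Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021).
\bibitem[Mar20]{Mar20} A. Margolis, \emph{Quasi-isometry classification of right-angled Artin groups that split over cyclic subgroups}, Groups Geom. Dyn. 14 (2020).
\bibitem[MSW03]{MSW03} L. Mosher, M. Sageev and K. Whyte, \emph{Quasi-actions on trees I. Bounded valence}, Ann. of Math. 158 (2003).
\bibitem[Nic04]{Nic04} B. Nica, \emph{Cubulating spaces with walls}, Algebr. Geom. Topol. 4 (2004).
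\bibitem[NR97]{NR97} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).
\bibitem[Pap05]{Pap05} P. Papasoglu, \emph{Quasi-isometry invariance of group splittings}, Ann. of Math. 161 (2005).
\bibitem[Pau01]{Pau01} S. D. Pauls, \emph{The large scale geometry of nilpotent Lie groups}, Comm. Anal. Geom. 9 (2001).
\bibitem[Sag95]{Sag95} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).
\bibitem[Sag97]{Sag97} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997).
\bibitem[SDS89]{SDS89} H. Servatius, C. Droms and B. Servatius, \emph{Surface subgroups of graph groups}, Proc. Amer. Math. Soc. 106 (1989).
\bibitem[Seg83]{Seg83} D. Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.
\bibitem[Why99]{Why99} K. Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. 99 (1999).
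\bibitem[Wri12]{Wri12} N. Wright, \emph{Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. 16 (2012).
\end{thebibliography}
\end{document}
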